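\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{prop}[sat]{Proposition}
\newtheorem{fact}[sat]{Fact}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BH}{\mathbb H}
\newcommand{\BS}{\mathbb S}
\newcommand{\CV}{\mathcal V}
\newcommand{\CD}{\mathcal D}
\newcommand{\D}{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Hyperbolic 3-manifolds with bounded rank]{Volume and Heegaard genus of hyperbolic 3-manifolds with bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first eigenvalue of the Laplacian of a closed hyperbolic 3-manifold with $k$-generated fundamental group is at most $C(k)$ divided by the volume. No assumption is made on the injectivity radius. The same method bounds the Heegaard genus of a closed orientable hyperbolic 3-manifold in terms of its rank alone, and answers McMullen's question on embedded balls in convex cores.
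\end{abstract}

\maketitle

\section{Introduction}

The volume of a closed hyperbolic 3-manifold $M$ controls many of its other invariants. By the thick-thin decomposition, the \emph{rank} of $\pi_1M$, that is, its least number of generators, is at most linear in $\vol(M)$. By a theorem of Schoen \cite{Schoen}, the first eigenvalue $\lambda_1(M)$ of the Laplacian is at least a constant times $\vol(M)^{-2}$. Biringer and Souto \cite{BS1} proved a converse for thick manifolds: only finitely many $M$ satisfy $\rank(\pi_1M)\le k$, $\lambda_1(M)\ge\delta$ and $\inj(M)\ge\epsilon$.

Here we remove the hypothesis on the injectivity radius. Writing $h(M)$ for the Cheeger constant, we prove:

\begin{sat}\label{thm:main}
For every $k$ there is a constant $C(k)$ such that every closed hyperbolic 3-manifold $M$ with $\rank(\pi_1M)\le k$ satisfies
$$h(M)\le\frac{C(k)}{\vol(M)}\qquad\text{and}\qquad\lambda_1(M)\le\frac{C(k)}{\vol(M)}.$$
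\end{sat}

So a family of closed hyperbolic 3-manifolds has bounded volume if and only if the rank is bounded above and $\lambda_1$ is bounded below. This contains the theorem of \cite{BS1}, since only finitely many $\epsilon$-thick manifolds have volume below a given bound \cite{BP}. Finiteness itself fails without thickness, because of Dehn filling. Cyclic covers of a fibered manifold show that the bound on $h(M)$ has the optimal order in the volume.

The method also yields a topological statement.

\begin{sat}\label{thm:genus}
For every $k$ there is a constant $g(k)$ such that every closed orientable hyperbolic 3-manifold $M$ with $\rank(\pi_1M)\le k$ has Heegaard genus at most $g(k)$.
\end{sat}

For manifolds that need not be closed, it answers a question of McMullen \cite{Problems}.

\begin{sat}\label{thm:balls}
For every $k$ there is a constant $r(k)$ such that if $M$ is a complete hyperbolic 3-manifold with $\rank(\pi_1M)\le k$, then every embedded ball in the convex core of $M$ has radius at most $r(k)$.
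\end{sat}

The closest earlier work is the memoir \cite{BS2} of Biringer and Souto. It proves Theorems \ref{thm:genus} and \ref{thm:balls} with constants that also depend on a lower bound for $\inj(M)$, and records the general statements as open. Bowditch \cite{Bow} bounded the radius of embedded balls in terms of the topology of $M$. Lackenby \cite{Lackenby} and Bachman--Cooper--White \cite{BCW} bounded $h(M)\vol(M)$ and the radius of embedded balls, respectively, in terms of Heegaard genus. The arithmetic case is the subject of the recent preprints \cite{CLM,Zev}. Li \cite{Li} showed that genus can exceed rank. Our constants come from compactness arguments and are not effective; in particular, we do not decide whether $g(k)$ can be taken linear.

\medskip

All three theorems are proved by sweeping out $M$ with surfaces of bounded area. We grow a region $W\subset M$, keeping its frontier in the thick part bounded. The region is part of a complex $X$ mapping to $M$, and what we control is not the rank of $\pi_1X$ but the dimension of $H^1(X;\BC^2)$. This dimension bounds Euler characteristics, and so areas. Unlike rank, it does not increase when we adjoin a root or an element conjugating one loop of $X$ to another. Such elements are exactly what short geodesics produce in geometric limits, so we may adjoin them freely. Near the frontier of $W$ we then pass to a geometric limit and take convex hulls. If a hull has large volume outside $W$, the Tameness Theorem lets us enlarge $W$. If not, $X$ is quasiconvex, and a minimal length graph shows that one more generator of $\pi_1M$ can be absorbed into $X$.

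The use of minimal length graphs and geometric limits follows White \cite{White} and Biringer--Souto \cite{BS1,BS2}; Lemma \ref{lem:graphs} is a version of a theorem of Kapovich--Weidmann \cite{KW}. That conjugating elements come for free is familiar from the theory of cost and $\ell^2$-Betti numbers \cite{Gaboriau,PT}. Acylindrical accessibility, which we need for Theorem \ref{thm:genus}, is put to related use in \cite{BS2,DeBlois}.

\medskip

Sections \ref{sec:weight} and \ref{sec:complexes} introduce the complexes we work with. In Sections \ref{sec:limits} and \ref{sec:stuck} we study their geometric limits, and Section \ref{sec:graphs} treats minimal length graphs. The sweepout is built in Section \ref{sec:sweep}. Theorems \ref{thm:main} and \ref{thm:balls} are deduced in Section \ref{sec:cor}, and Theorem \ref{thm:genus} in Section \ref{sec:genus}.

\section{Twisted cohomology and rank}\label{sec:weight}

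Until Section \ref{sec:cor}, the manifold $M=\BH^3/\Gamma$ is orientable and convex cocompact, possibly closed. Lift $\Gamma$ to $\SL_2\BC$ \cite{Culler}. Every $\gamma\ne1$ is loxodromic, so $\gamma-1$ is invertible on $\BC^2$.

A \emph{complex over $M$} is a finite, possibly disconnected, complex $X$ with a map to $M$. We write $H^j(X)$ for its cohomology with the twisted coefficients $\BC^2$, and $h^j(X)$ for the dimension. The \emph{group} of a component is the image of its fundamental group in $\Gamma$, and the component is \emph{essential} if its group is nontrivial. Essential components have $H^0=0$. An essential circle, annulus, torus or solid torus has no cohomology at all, because a central element $\gamma$ has $\gamma-1$ invertible.

\begin{defi}
An \emph{$(m,r)$-system} for $X$ consists of $r$ elements and $m$ subgroups that together generate $\Gamma$, each subgroup being conjugate to the group of some component of $X$. The \emph{weight} of $X$ is
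$$\wt(X)=\tfrac12h^1(X)+\min\{m+r : X\text{ has an $(m,r)$-system}\}.$$
\end{defi}

\begin{lem}\label{lem:moves}
None of the following operations increases the weight.
\begin{enumerate}
\item Replacing $X$ by $X'$, when there is a map $X\to X'$ over $M$, up to homotopy, that is bijective on $\pi_0$ and surjective on $\pi_1$.
\item Gluing $X$ to a complex $Y$ along a complex $A$ that maps to both over $M$, when all components of $A$ are essential and $H^1(Y)\to H^1(A)$ is injective.
\item Deleting an open edge that lies on no 2-cell, or deleting a component whose group is trivial or cyclic.
\end{enumerate}
\end{lem}

In (2) we mean the double mapping cylinder, which is equivalent to the usual gluing if $A$ is a subcomplex of $X$. An important case is the attachment of an annulus along two essential loops that are homotopic in $M$.

\begin{proof}
In (1) and (2) the groups of components can only grow, so it suffices to see that $H^1$ of the new complex injects into $H^1(X)$. This is clear in (1). In (2), since $H^0(A)=0$, the Mayer--Vietoris sequence embeds it in the kernel of $H^1(X)\oplus H^1(Y)\to H^1(A)$, and this kernel meets $H^1(Y)$ trivially.

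For (3), we may use each component at most once in a system, replacing a second conjugate by the conjugating element. Deleting an edge gives a complex $X'$ and an exact sequence
\begin{equation}\label{eq:edge}
H^0(X')\to\BC^2\to H^1(X)\to H^1(X')\to0.
\end{equation}
So $h^1$ does not increase, and $m+r$ increases by at most one. If both endpoints lie in essential components of $X'$, then $h^1$ drops by two. Otherwise one of the groups involved is trivial and can be omitted, so $m+r$ need not increase. Finally, a cyclic group can be replaced in a system by its generator.
\end{proof}

By \eqref{eq:edge}, attaching an arc to $X$ increases $h^1$ by at most two.

\section{Bounded complexes and the thick part}\label{sec:complexes}

Fix a small Margulis constant $\mu$. The \emph{tubes} of $M$ are the closures of those components of the $\mu$-thin part whose radius is at least 2. Let $\Theta$ be the closure of their complement, a connected manifold bounded by flat tori. We take $\mu$ so small that the lifts of the tubes to $\BH^3$, which are convex, are at distance at least 1 from each other.

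The manifold $\Theta$ and a collar of its boundary have uniformly bounded geometry. So we can triangulate $M$ in such a way that $\Theta$ is a subcomplex and the simplices meeting $\Theta$ have diameter at most 1 and are uniformly bilipschitz to standard simplices; see for instance \cite{BowTri}. Fix such a triangulation. By a \emph{vertex} we mean a vertex of $\Theta$. For a finite set $\CV$ of vertices, let $\langle\CV\rangle$ be the subcomplex of $\Theta$ that it spans, and let $W(\CV)$ be the union of $\langle\CV\rangle$ with all the tubes. A \emph{frontier edge} of $\CV$ is an edge of $\Theta$ with exactly one endpoint in $\CV$.

\begin{defi}
A \emph{$D$-complex} with vertex set $\CV$ is a complex over $M$ obtained from $W(\CV)$ by attaching at most $D$ cells of dimension at most two, where $\CV$ has at most $D$ frontier edges. The added 0-cells and 1-cells must map onto vertices and edges of $\Theta$. The added 2-cells must be attached along edge loops of length at most $D$ lying over $\Theta$.
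\end{defi}

The union of the tubes is a $D$-complex with $\CV=\emptyset$, and its weight is at most $\rank\Gamma$. Further examples come from immersed manifolds.

\begin{defi}
A \emph{region} is an immersion $p:N\to M$ of a compact 3-manifold, with a decomposition $\D N=\Sigma\cup\D_0N$ into subsurfaces, such that:
\begin{itemize}
\item $p$ is injective on each component of the preimage of the open star of any vertex;
\item $p(\D_0N)$ lies in the tubes and misses these stars.
\end{itemize}
We write $N^+$ for the union of $N$ with all the tubes, glued along $\D_0N$ by $p$.
\end{defi}

\begin{lem}\label{lem:discrete}
Given $k$ and $A$, there is $D$ with the following property. Suppose that a region has $\area(\Sigma)\le A$ and $\wt(N^+)\le k$, and that $p(N)$ misses some tetrahedron of $\Theta$. Then there is a $D$-complex of weight at most $k$ whose vertex set $\CV$ satisfies:
\begin{enumerate}
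\item all but at most $D$ of the vertices of tetrahedra of $\Theta$ contained in $p(N)$ belong to $\CV$, and the star of each vertex in $\CV$ meets $p(N)$;
\item $\vol(p^{-1}(Q))\le D(1+|\CV\cap Q|)$ for every union $Q$ of tetrahedra of $\Theta$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof, bounded means bounded in terms of $k$ and $A$. Let $m(x)=|p^{-1}(x)|$. Choose a barycenter $b_\sigma$ at random in the central part of each simplex $\sigma$, and let $\sigma^*$ be the resulting closed dual cell. By the Crofton formula and the Poincar\'e inequality, some choice has the following properties, for a bounded number $a$. The surface $p(\Sigma)$ is transverse to the dual cells and crosses the edges dual to triangles of $\Theta$ at most $a$ times in all, and
\begin{equation}\label{eq:poincare}
\sum_{\Delta\subset\Theta}\int_\Delta|m-m(b_\Delta)|\le a,
\end{equation}
where $\Delta$ runs over tetrahedra. These dual edges form a connected graph, on which $m$ vanishes somewhere and changes only at the crossings. Hence $m\le a$ on this graph.

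\medskip\noindent\emph{The vertex set.} Call a vertex $v$ \emph{clean} if there is no crossing on the edges dual to the triangles of $\Theta$ at $v$. Then $m$ has a constant value $m(v)$ on these edges. Boundedly many vertices are not clean, and adjacent clean vertices have the same value. So the set $\CV_1$ of clean vertices with $m(v)\ge1$ has boundedly many frontier edges.

We claim that the inessential components of $\langle\CV_1\rangle\cap\D\Theta$ have bounded total size. Each is adjacent to a frontier edge, so their number is bounded. Each has a regular neighborhood in $\D\Theta$ with bounded perimeter, which lifts to the flat cylinder bounding a lifted tube. If the meridian is longer than this perimeter, the neighborhood lies in a disk of bounded area. If not, the tube has bounded radius and its whole boundary has bounded area. This proves the claim.

Remove the vertices of these components from $\CV_1$. An inessential component of the complex spanned by the remaining vertices misses $\D\Theta$ and lifts to $\BH^3$. By the isoperimetric inequality these components also have bounded total size. Remove their vertices too, and call the result $\CV$. It has boundedly many frontier edges, and all components of $\langle\CV\rangle$ and of $\langle\CV\rangle\cap\D\Theta$ are essential. Property (1) is clear, and (2) follows from \eqref{eq:poincare} and $m(b_\Delta)\le a$.

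\medskip\noindent\emph{The complex.} Let $\CD$ be the nerve that has a $j$-simplex for each component of $p^{-1}(\sigma^*)$, for each $j$-simplex $\sigma$ of $M$. It maps simplicially to $M$. The natural map $N\to\CD$ is bijective on $\pi_0$ and surjective on $\pi_1$. So if we attach the tubes to $\CD$ along $\D_0N$, we get a complex of weight at most $k$. We discard the 3-simplices of $\CD$, which do not affect the weight.

Let $\CD_\Theta$ be the union of the closed triangles of $\CD$ lying over triangles of $\Theta$. There are at most $2a$ over each. If $v$ is clean, the dual edges of the triangles of $\Theta$ at $v$ form a connected graph in $v^*$. Its preimage consists of $m(v)$ copies of it, and these lie in different components of $p^{-1}(v^*)$ by the injectivity assumption. The same holds for edges at $v$. Thus $\CD_\Theta$ is a covering space, of degree $m(v)$ at $v$, over the 2-skeleton of the complex spanned by the clean vertices. In particular its part $\CD_\CV$ over $\langle\CV\rangle$ is a finite cover of the 2-skeleton of $\langle\CV\rangle$, and $\CD_\Theta\setminus\CD_\CV$ has boundedly many simplices.

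We now apply Lemma \ref{lem:moves} four times. First, an edge that is neither in $\CD_\Theta$ nor over a tube lies on no triangle; delete all such edges and any isolated vertices. Second, collapse $\CD_\CV$ onto $\langle\CV\rangle$. This is allowed, since $\Gamma$ is torsion free, so that the components of $\CD_\CV$ are essential, and since $H^1(\langle\CV\rangle)\to H^1(\CD_\CV)$ is injective by transfer. Third, collapse all essential components of the preimage of each tube onto that tube. The complex now contains $W(\CV)$.

Finally, let $Y$ be an inessential component of the preimage of a tube. It misses $\langle\CV\rangle$, so the sets $Y\cap\CD_\Theta$ have bounded total size. Make each component of $Y\cap\CD_\Theta$ simply connected by attaching boundedly many 2-cells of bounded perimeter, and join these components by a tree. There is a map over $M$ from $Y$ to this simply connected complex that is the identity on $Y\cap\CD_\Theta$. Replace $Y$ by it, and delete the tree. What remains is a $D$-complex for a bounded $D$.
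\end{proof}

\section{Geometric convergence and free ends}\label{sec:limits}

A \emph{bounded sequence} is a sequence of $D'$-complexes $X_i$ over manifolds $M_i=\BH^3/\Gamma_i$, for some $D'$ independent of $i$. We denote the vertex sets by $\CV_i$. From now on bounded means bounded independently of $i$, and we pass to subsequences freely.

There are finitely many sequences of vertices, called \emph{sites}, that drift apart from each other, such that all frontier edges and added cells stay a bounded distance from the sites. Far from the sites, $X_i$ is locally either all of $M_i$ or just the union of the tubes.

Based at a site, the $M_i$ converge geometrically to a manifold $M_\infty=\BH^3/G$; see \cite{BP}. The triangulated thick parts converge to a triangulated submanifold $\Theta_\infty$. Its complementary components, which we still call tubes, are solid tori or cusp neighborhoods. On each ball there are only finitely many combinatorial possibilities. So the $X_i$ converge to a complex $X_\infty$, obtained from $W_\infty=\langle\CV_\infty\rangle\cup\{\text{tubes}\}$ by adding finitely many cells. We adjust the almost isometric maps $\phi_i$, from growing compact subsets of $M_\infty$ to $M_i$, so that they are simplicial on $\Theta_\infty$, are isometric on radial segments in the cusps, and identify $X_\infty$ with $X_i$ over their domains. They remain bilipschitz with a universal constant.

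Let $\tilde X$ and $\tilde W$ be the pullbacks of $X_\infty$ and $W_\infty$ to $\BH^3$. When speaking of images and path metrics we ignore the added 2-cells. A \emph{piece} is a component $Z$ of $\tilde X$. Outside finitely many $G$-orbits, each piece is just one lifted tube. For a piece $Z$, we write
\begin{itemize}
\item $L_Z$ for its stabilizer in $G$, and $M_Z=\BH^3/L_Z$;
\item $W_Z=Z\cap\tilde W$, so that $W_Z/L_Z$ embeds in both $M_Z$ and $M_\infty$;
\item $\Lambda_Z\subset\BS^2_\infty$ for the accumulation set of its image, and $C_Z$ for the convex hull of $\Lambda_Z$.
\end{itemize}
The piece is \emph{large} if $|\Lambda_Z|>2$ and \emph{small} otherwise.

Fix a depth $t\ge2$. Let $M_Z^\circ$ be obtained from $M_Z$ by removing the points at depth more than $t$ in each lifted cusp with nontrivial stabilizer in $L_Z$. The \emph{cone} on a subset of the thick part is its union with the radial segments or rays that run from it into the tubes, as far as the cores. Let $U_Z\subset M_Z^\circ$ be the truncated cone on the part of $\langle\CV_\infty\rangle$ that belongs to $Z$. It has compact frontier in $M_Z^\circ$. So each end of $M_Z^\circ$ has a neighborhood that is either contained in $U_Z$ or disjoint from it, and in the second case we call the end \emph{free}.

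If $L_Z$ is elementary, then $M_Z^\circ$ has one end. In that case either $U_Z$ is compact and $Z$ is small, or $\Lambda_Z=\BS^2_\infty$ and there is no free end. In general $L_Z$ need not be finitely generated, but we will see that the following still applies to the free ends.

\begin{fact}\label{fact:tame}
In a hyperbolic 3-manifold with finitely generated nonelementary fundamental group, the complement of the cusps has finitely many ends. Each has a neighborhood $S\times[0,\infty)$, where $S$ is compact and $\chi(S)<0$. The end is either geometrically finite, and cut off by a boundary component of the convex core with area $2\pi|\chi(S)|$, or degenerate. A degenerate end lies in the convex core and is exited by simplicial hyperbolic surfaces of area at most $2\pi|\chi(S)|$ that are homotopic to level surfaces within the neighborhood.
\end{fact}

This is the Tameness Theorem \cite{Agol,CG} combined with work of Canary \cite{Canary}. In the degenerate case, the embeddedness of least area incompressible surfaces \cite{FHS}, applied to a compact part of the product doubled along its vertical boundary, replaces these surfaces by \emph{embedded} level surfaces of area at most $4\pi|\chi(S)|$.

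\begin{lem}\label{lem:ends}
If $Z$ is large, then $M_Z^\circ$ has finitely many free ends, each as in Fact \ref{fact:tame}. The set $C_Z/L_Z$ is obtained from $M_Z$ by removing the regions beyond the convex core in the geometrically finite free ends. In particular, $\Lambda_Z$ has no isolated points and $U_Z\setminus(C_Z/L_Z)$ is precompact.
\end{lem}

\begin{proof}
We may assume that $L=L_Z$ is nonelementary. Since $Z/L\to M_Z$ is $\pi_1$-surjective, $\pi_1M_Z^\circ$ is carried by the union of $U_Z$ and a compact set. Thicken $U_Z$ to a submanifold, compress its frontier as much as possible, and discard spheres. This changes $U_Z$ only on a compact set, and gives a submanifold whose frontier $F$ is compact and $\pi_1$-injective.

There are finitely many complementary components $E$, each a vertex space of the graph of groups decomposition of $L$ along $F$. Choose a compact connected $E_0\subset E$ that contains the frontier of $E$ and is so large that $E_0\cup(M_Z^\circ\setminus E)$ carries $L$. By the normal form theorem, $\pi_1E_0\to\pi_1E$ is onto. So $\pi_1E$ is finitely generated. As $E$ lifts homeomorphically to $\BH^3/\pi_1E$, its ends are isometric to ends of the complement of the cusps in that manifold.

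Suppose that such an end faces a component $\Omega$ of the domain of discontinuity of $\pi_1E$. Each point of $\Omega$ has a half-space neighborhood that embeds in $M_Z$ and misses the image of $Z$. So $\Omega$ is a component of the domain of discontinuity of $L$, and is disjoint from $\Lambda_Z$. This also shows that $\pi_1E$ is nonelementary when $E$ is noncompact, so Fact \ref{fact:tame} applies. Conversely, a ray to a point outside $\Lambda_Z$ exits a free end and leaves the convex core, so that end is geometrically finite. Thus $\BS^2_\infty\setminus\Lambda_Z$ is exactly the union of the translates of these components $\Omega$, and the lemma follows.
\end{proof}

We now cut off the free ends and move the result back to $M_i$. The point is that the area bound does not depend on $D'$.

\begin{prop}\label{prop:regions}
There is $A=A(k)$ with the following property. Let $(X_i)$ be a bounded sequence of weight at most $k$, and let $Z$ be a large piece at one of its sites. Then $\area(\D C_Z/L_Z)\le4\pi k$. Moreover, let $K$ be a compact subset of $C_Z/L_Z$ lying over $\Theta_\infty$. For large $i$ there are regions $p_i:N_i\to M_i$ with $\area(\Sigma_i)\le A$ and $\wt(N_i^+)\le k$ such that:
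\begin{enumerate}
\item in the thick part, $p_i(N_i)$ agrees with $\langle\CV_i\rangle$ outside a bounded neighborhood of the sites;
\item $p_i(N_i)$ contains every tetrahedron of $\langle\CV_i\rangle$, except possibly for the finitely many that in the limit belong to a small piece or are not contained in the hull of their piece;
\item $K$ embeds in $N_i$ by a map covering $\phi_i$.
\end{enumerate}
\end{prop}

If $C_Z$ is planar, we count both of its sides as boundary.

\begin{proof}
At each site choose one large piece from each orbit; we denote any of them by $Z$. In each degenerate free end choose a simplicial hyperbolic surface beyond $U_Z$ and $K$. Take $t$ so large that these surfaces and $\D C_Z/L_Z$ meet the removed cusps only in totally geodesic neighborhoods of their punctures. Cut off the degenerate free ends along the corresponding embedded level surfaces. Cut off the other free ends along the boundary of a very thin neighborhood of $C_Z/L_Z$. What remains is a deformation retract $N_Z$ of $M_Z^\circ$ that agrees with $U_Z$ outside a compact set. Its frontier $\Sigma_Z$ has area at most $4\pi|\chi(\Sigma_Z)|$, and all its components have negative Euler characteristic.

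Call a tube of $M_i$ \emph{long} if its radius exceeds $\rho_i$. Here $\rho_i\to\infty$ so slowly that each tube converging to a cusp at a site is eventually long. Let $U_i$ be the cone on $\langle\CV_i\rangle$, with the points at depth more than $t$ in long tubes removed. Outside a compact set, $\phi_i$ identifies the disjoint union of the $N_Z$ at a site with $U_i$. So we can remove a large ball about each site from $U_i$, and glue in the parts of the $N_Z$ lying over it. This gives a region $N_i$ satisfying (1)--(3); the injectivity condition holds because each $N_Z$ is a subset of a cover of $M_\infty$. The surface $\Sigma_i$ is a copy of $\bigsqcup\Sigma_Z$. The rest of the boundary, $\D_0N_i$, lies at depth $t$ in the long tubes and consists of essential annuli and tori.

We next compare weights. A small piece that contains a tube has the same stabilizer as the tube, and we collapse it into the tube. Any other small piece corresponds to a component of $X_i$ with trivial or cyclic group, which we delete. For a large piece, $Z/L_Z\to M_Z$ is $\pi_1$-surjective, and $M_Z$ deformation retracts to the union of $N_Z$ and the removed cusps. After pushing the cusps of $W_Z/L_Z$ radially into the union of $U_Z$ and their removed parts, the composite map is the identity outside a compact set. Its $\pi_1$-surjectivity is witnessed by finitely many compactly supported homotopies, which persist in $M_i$.

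For large $i$ we therefore get a map as in Lemma \ref{lem:moves}(1), from what is left of $X_i$ to a union of $N_i$ and tubes, glued along some components of $\D_0N_i$. Gluing the other components of $\D_0N_i$ to the tubes, and adding any missing tubes, is allowed by Lemma \ref{lem:moves}(2). Hence $\wt(N_i^+)\le k$.

Since the tubes and $\D_0N_i$ have no cohomology, $h^1(N_i)=h^1(N_i^+)\le2k$. Also $h^3(N_i)=0$, since each component has boundary or is essential. As the coefficients have dimension two,
$$|\chi(\Sigma_i)|=-\chi(\D N_i)=-2\chi(N_i)\le h^1(N_i)\le2k.$$
Both area bounds follow.
\end{proof}

\section{Limits of complexes that cannot grow}\label{sec:stuck}

From now on, $D=D(k)$ is the constant that Lemma \ref{lem:discrete} provides for $k$ and $A(k)$.

\begin{defi}
A sequence of vertex sets $(\CV_i)$ is \emph{stuck} if the number of vertices outside $\CV_i$ tends to infinity, and no subsequence admits $D$-complexes of weight at most $k$ whose vertex sets $\CV_i'$ satisfy $|\CV_i'|>|\CV_i|$ with $|\CV_i'\triangle\CV_i|$ bounded.
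\end{defi}

\begin{prop}\label{prop:qi}
Let $(X_i)$ be a bounded sequence of weight at most $k$ whose vertex sets are stuck. After passing to a subsequence, one can attach boundedly many annuli of bounded size to $X_i$, along essential loops, so that the components of the pullback of $X_i$ to $\BH^3$ are uniformly quasi-isometrically embedded.
\end{prop}

\begin{proof}
\emph{Step 1: joining pieces.} Fix a site. Suppose that a nontrivial $\gamma\in G$ stabilizes two different pieces. Each contains an edge path over the thick part from a vertex to its $\gamma$-translate. Join these two paths by a rectangle, made of an arc, its $\gamma$-translate and a 2-cell, and extend equivariantly. For large $i$ this attaches an annulus of bounded size to $X_i$ along essential loops. The result is a bounded sequence of weight at most $k$, with the same vertex sets and sites.

There are countably many elements and pieces. So we can perform a sequence of these moves such that, in the union of all the stages,
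\begin{equation}\label{eq:closed}
\text{different pieces have trivially intersecting stabilizers.}
\end{equation}
Let $Z$ be a piece of the union, with stabilizer $L$. It is an increasing union of pieces $Z_n$ of the finite stages, with stabilizers $L_n$. We will show that for large $n$, the piece $Z_n$ contains all the original pieces in $Z$ and is quasi-isometrically embedded.

If all the $Z_n$ are small, then $L$ is elementary and $Z$ contains at most one tube. It contains one if $L$ is parabolic, by \eqref{eq:closed}. So for large $n$ we have $L_n=L$, and $Z_n$ is either a tube with an $L$-cocompact set attached, or cocompact under a trivial or loxodromic cyclic group. The claim is then clear. Assume from now on that the $Z_n$ are large, and let $C$ be the closure of $\bigcup C_{Z_n}$.

\medskip\noindent\emph{Step 2: a volume bound.} Apply Proposition \ref{prop:regions} at stage $n$, with any compact set $K\subset C_{Z_n}/L_n$ over the thick part. By part (1) of that proposition, $p_i(N_i)$ misses a tetrahedron for large $i$. So Lemma \ref{lem:discrete} gives $D$-complexes of weight at most $k$, whose vertex sets $\CV_i'$ have $|\CV_i'\triangle\CV_i|$ bounded.

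Hulls only grow from one stage to the next. Part (2) of the proposition therefore gives $|\CV_i\setminus\CV_i'|\le B_0$, where $B_0$ is independent of $n$ and $K$. Since $(\CV_i)$ is stuck, $|\CV_i'\setminus\CV_i|\le B_0$ for large $i$ as well. Now apply Lemma \ref{lem:discrete}(2) to the union of the tetrahedra not in $\langle\CV_i\rangle$. It bounds the volume of the part of $K$ outside $\tilde W/L_n$, independently of $n$ and $K$.

Thus the volumes of $(C_{Z_n}\setminus\tilde W)/L_n$ are uniformly bounded, and so are the areas of $\D C_{Z_n}/L_n$. A fundamental domain for $L$ injects into $\BH^3/L_n$, and volume and boundary area are locally continuous under convergence of convex sets. Hence
\begin{equation}\label{eq:finite}
\vol\big((C\setminus\tilde W)/L\big)<\infty,\qquad\area(\D C/L)<\infty.
\end{equation}

\medskip\noindent\emph{Step 3: the set $(C\setminus W_Z)/L$ is precompact.} Call a component $P$ of $\tilde W$ \emph{foreign} if it does not belong to $Z$. Choose $\eta>0$ so that the $\eta$-neighborhoods of the components of $\tilde W$ are disjoint. By \eqref{eq:closed}, the $\eta$-neighborhood of a foreign component embeds in $\BH^3/L$.

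Let $P_s$ be the $s$-neighborhood of $P$, and let $P$ run over representatives of the $L$-orbits of foreign components. By \eqref{eq:finite} and the coarea formula, there is $s\in(0,\eta)$ for which the sets $C\cap P_s$ have finite total perimeter. Each has complement of infinite volume, since either $L$ is infinite or $W_Z$ has infinite volume. By the isoperimetric inequality in $\BH^3$, such a set has volume at most half its perimeter. So $(C\setminus W_Z)/L$ has finite volume.

The surface $\D C/L$ is complete and hyperbolic in its path metric \cite{EM}. Having finite area, it is compact apart from finitely many cusps. The loop around a cusp is nontrivial in $L$. Otherwise $\D C$ itself would have a cusp, converging to an isolated point of the closure of $\bigcup\Lambda_{Z_n}$, and there is no such point by Lemma \ref{lem:ends}. So the loop is parabolic, and the cusp eventually enters the corresponding tube. That tube belongs to $Z$ by \eqref{eq:closed}. Hence $(\D C\setminus W_Z)/L$ is precompact.

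The complement of $W_Z$ is covered by foreign tubes and by the connected sets $\Delta\setminus W_Z$, where $\Delta$ is a tetrahedron of the thick part. Each of these that meets $C$ either meets $\D C$ or lies in $C$. Only finitely many orbits meet $\D C$. By finiteness of volume, only finitely many orbits of tetrahedra lie in $C$, and no foreign tube does. Finally, suppose that a foreign tube $T$ meets $\D C$. Then $T\cap\D C$ is compact and $T\cap C$ has finite volume. Every unbounded component of the complement of a compact set in $T$ has infinite volume, so $T\cap C$ is compact. This completes the step.

\medskip\noindent\emph{Step 4: a finite stage suffices.} Choose a ball $Q$ meeting $C$ whose $L$-translates cover the 1-neighborhood of $C\setminus W_Z$, and fix $z_0\in Z_0$. Take $n$ so large that $Z_n$ contains:
\begin{itemize}
\item the set $W_Z\cap Q$;
\item the points $\gamma z_0$, for all $\gamma\in L$ with $\gamma Q\cap Q\ne\emptyset$;
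\item a representative of each $L$-orbit of original pieces in $Z$ that are not single tubes.
\end{itemize}
These are finitely many conditions. A path of length $\ell$ in $C$ can be cut into $O(\ell+1)$ subpaths, each lying in $W_Z$ or in a translate of $Q$. By induction along the path, a path in $C$ starting in $Q$ is shadowed by a path in $Z_n$ of length $O(\ell+1)$, which passes through $\gamma z_0$ whenever the original path visits $\gamma Q$.

It follows that $L_n=L$ and $W_Z\cap C\subset Z_n$. Every tube of $Z$ meets $C$, so $Z_n$ contains all the original pieces in $Z$, and $C=C_{Z_n}$. The shadowing also gives a coarsely Lipschitz map $C\to Z_n$ that moves points of $\BH^3$ a bounded distance.

By Lemma \ref{lem:ends}, every point of $Z_n$ either lies in a tube or is at bounded distance in $Z_n$ from the image of this map. A tube $T$ of $Z$ is convex, and $C$ contains its axis or a ray to its parabolic point. So each $x\in T$ is joined within $T$, by a path of length $d(x,C)+O(1)$, to a point of $T\cap C$ near the projection of $x$ to $C$. Now join two points of $Z_n$ by following these paths and the shadow of a geodesic in $C$. The length is linearly bounded by their distance in $\BH^3$, unless the two projection segments fellow travel for a long time. As different tubes are convex and at distance at least 1, this happens only if both points lie in the same tube, where they are joined by a geodesic. So $Z_n$ is quasi-isometrically embedded.

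\medskip\noindent\emph{Step 5: from local to global.} There are finitely many sites, and finitely many orbits of pieces other than single tubes. So at some finite stage all pieces at all sites are quasi-isometrically embedded, with common constants. Far from the sites, the pullback of $X_i$ is locally $\BH^3$ or a union of disjoint convex sets. Hence there is $\lambda$ such that, for every $\rho$ and all large $i$, each geodesic of length $\rho$ in the pullback of $X_i$ maps to a $(\lambda,\lambda)$-quasigeodesic. The local-to-global principle for quasigeodesics in $\BH^3$ finishes the proof.
\end{proof}

\section{Short graphs between convex sets}\label{sec:graphs}

The next lemma will be used to absorb generators into a complex. It is a variant of the results of \cite{White,KW,BS1}, and we include a proof of the form we need.

\begin{lem}\label{lem:graphs}
Fix $m$, $r$ and $\epsilon>0$. Suppose that each $\Gamma_i$ is nonelementary and is generated by subgroups $H^1_i,\dots,H^m_i$ and elements $g^1_i,\dots,g^r_i$. Let $K^j_i\subset\BH^3$ be a closed convex $H^j_i$-invariant set such that nontrivial elements of $H^j_i$ move all points outside $K^j_i$ by at least $\epsilon$. After passing to a subsequence, one of the following holds.
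\begin{enumerate}
\item We can conjugate and reorder the pairs $(H_i^j,K_i^j)$ and choose new elements $g^j_i$, still generating $\Gamma_i$, so that one of $d(K_i^1,K_i^2)$, $d(K_i^1,g_i^1K_i^1)$, or the translation length of $g_i^1$ is bounded.
\item There is $c$ such that every ball of radius at least $c$ in the convex hull of the limit set of $\Gamma_i$ lies within distance $c$ of a single translate of some $K_i^j$.
\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $i$. Consider connected graphs of groups with first Betti number $r$, trivial edge groups, $m$ \emph{special} vertices carrying the $H^j$, and trivial groups at the other vertices. Equip such a graph with an epimorphism from its fundamental group to $\Gamma$ that restricts to a conjugation on each $H^j$. Realize its Bass--Serre tree equivariantly in $\BH^3$: a special vertex $v$ is assigned the corresponding translate $K_v$ of some $K^j$, any other vertex is assigned a point $K_v$, and an edge is assigned a geodesic segment between the sets at its ends. The \emph{length} is the sum of the lengths of the edges, one from each orbit.

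Choose such an object with length within 1 of the infimum. We may assume that the vertices that are not special have valence at least three, so that there are at most $3(m+r)$ edges. Consider the subgraph formed by the edges whose lengths stay bounded. If it contains a cycle or joins two special vertices, we are in case (1). Otherwise collapse its components. Then all edge lengths tend to infinity, and the total length is within a bounded amount $\delta$ of the infimum.

Parametrize the edges $e$ at a vertex $v$ of the tree by arclength from $K_v$. By near-minimality,
\begin{equation}\label{eq:leave}
d(e(s),K_v)\ge s-\delta.
\end{equation}
We claim that for every $\Delta$ there is $s$, independent of $i$, such that any two edges $e\ne e'$ at $v$ satisfy $d(e(s),e'(s))>\Delta$. Suppose that $d(e(s),e'(s))\le\Delta$. If $e$ and $e'$ lie in different orbits of oriented edges, slide the initial point of $e'$ along $e$ to $e(s)$. This saves length at least $s-\Delta$, so $s\le\delta+\Delta$. If $e'=\gamma e$ with $\gamma$ in the vertex group, then $\gamma$ moves the projection of $e(s)$ to $K_v$ by at least $\epsilon$. Projection to a convex set contracts exponentially, so \eqref{eq:leave} gives $\epsilon\cosh(s-\delta-\Delta)\le\Delta$ once $s>\delta+\Delta$. The claim follows.

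By \eqref{eq:leave} and the claim, a path that enters $K_v$ along one edge, crosses it geodesically and leaves along another edge is a uniform quasigeodesic. Since the edges are long, the tree of spaces formed by the sets $K_v$ and the edges is uniformly quasi-isometrically embedded in $\BH^3$. Its image is $\Gamma$-invariant and uniformly quasiconvex, so it comes within a bounded distance of each point of the convex hull of the limit set.

Far from the special sets, the tree of spaces is locally a union of boundedly many segments, into which a large hyperbolic ball cannot be quasi-isometrically embedded. So a large ball in the hull stays near the special sets. These are far apart, so it stays near only one. This is case (2).
\end{proof}

\section{Sweepouts of manifolds with bounded rank}\label{sec:sweep}

Call a vertex \emph{$R$-central} if the ball of radius $R$ about a lift of it lies in the convex hull of the limit set of $\Gamma$. In a closed manifold every vertex is $R$-central. We can now show that a $D$-complex can be enlarged until it fills nearly all of the convex core.

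\begin{prop}\label{prop:grow}
There is $R=R(k)$ with the following property. Let $\CV$ be the vertex set of a $D$-complex of weight at most $k$, and suppose that more than $R$ of the $R$-central vertices lie outside $\CV$. Then there is a $D$-complex of weight at most $k$ whose vertex set $\CV'$ satisfies $|\CV'|>|\CV|$ and $|\CV'\triangle\CV|\le R$.
\end{prop}

\begin{proof}
If not, there is a counterexample $\CV_i$ in a manifold $M_i$ for each $R=i$, and the sequence $(\CV_i)$ is stuck. Consider all bounded sequences $(X_i)$, defined on subsequences and with vertex sets $\CV_i$, that have $(m,r)$-systems with
$$\tfrac12h^1(X_i)+m+r\le k.$$
Choose one with $m+2r$ as small as possible. Attaching annuli along essential loops preserves this inequality. So by Proposition \ref{prop:qi} we may assume that the components of the pullback of $X_i$ are uniformly quasi-isometrically embedded.

Each subgroup $H^j_i$ of the system is the stabilizer of such a component $Z^j_i$. Let $K^j_i$ be the closed convex hull of its image, which lies in a bounded neighborhood of that image. We check the hypothesis of Lemma \ref{lem:graphs}. Suppose that a nontrivial element of $H^j_i$ moves a point $y$ by less than $\epsilon$. It also moves the projection of $y$ to $K^j_i$ by less than $\epsilon$. If $\epsilon$ is small, both points lie so deep in a lifted tube $T$ that the image of $Z^j_i$ enters the interior of $T$. The only part of $X_i$ over the interior of a tube is the tube itself. Hence $T\subset Z^j_i$ and $y\in K^j_i$, as required.

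Suppose that case (1) of Lemma \ref{lem:graphs} holds. If $K_i^1$ is at bounded distance from $K_i^2$, then $Z_i^1$ and $Z_i^2$ either coincide or can be joined by an edge path of bounded length over the thick part. Attaching this arc to $X_i$ raises $\frac12h^1$ by at most one and lowers $m$ by one. In the same way, if $K_i^1$ is at bounded distance from $g_i^1K_i^1$, we can lower $r$ by one. Suppose finally that $g_i^1$ has bounded translation length. If it is trivial, omit it. Otherwise it lies in the group of a tube, or it is represented by an essential edge loop of bounded length, which we add to $X_i$ as a new component. Then $h^1$ is unchanged and $(m,r)$ becomes $(m+1,r-1)$. Each possibility contradicts the choice of $m+2r$.

So case (2) holds. Choose $i$-central vertices $x_i\notin\CV_i$ whose distance from the sites tends to infinity. Near $x_i$, the complex $X_i$ consists of tubes only. There is $c'$ such that for any fixed large $\rho$, and all large $i$, the $\rho$-ball about a lift $\tilde x_i$ lies within $c'$ of the image of one component of the pullback. That component is quasi-isometrically embedded, so near $\tilde x_i$ it is a single tube $T$. But $T$ is convex and $\tilde x_i$ is not in its interior, so the ball contains a point at distance at least $\rho$ from $T$. For $\rho>c'$ this is a contradiction.
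\end{proof}

\begin{sat}\label{thm:sweep}
For every $k$ there is $w$ with the following property. If $M$ is orientable and convex cocompact with $\rank(\pi_1M)\le k$, there are finite sets of vertices $\emptyset=\CV_0,\CV_1,\dots,\CV_n$ such that:
\begin{enumerate}
\item each has at most $w$ frontier edges;
\item consecutive sets differ by one vertex;
\item $\CV_n$ contains all but at most $w$ of the $w$-central vertices.
\end{enumerate}
If $M$ is closed, we may take the sequence to be increasing, and $\CV_n$ to consist of all vertices.
\end{sat}

\begin{proof}
Start with the union of the tubes and apply Proposition \ref{prop:grow} repeatedly. The process stops, because finite vertex sets with at most $D$ frontier edges have size bounded in terms of $M$. This is clear if $M$ is closed. Otherwise it holds because $M$ has finitely many tubes and positive Cheeger constant. Interpolate one vertex at a time, and if $M$ is closed add the remaining vertices at the end. As valences are uniformly bounded, this gives (1)--(3).

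To make the sequence increasing we use the argument of Bienstock and Seymour \cite{BiSe}. Let $f(\CV)$ be the number of frontier edges, and note that
$$f(\CV\cup\CV')+f(\CV\cap\CV')\le f(\CV)+f(\CV').$$
Consider all sequences from $\emptyset$ to the set of all vertices with $f(\CV_j)\le w$ and $|\CV_{j+1}\setminus\CV_j|\le1$. Choose one that minimizes $\sum f(\CV_j)$, and subject to this $\sum|\CV_j|$. Then $f(\CV_j\cup\CV_{j+1})\ge f(\CV_{j+1})$, since otherwise we could replace $\CV_{j+1}$ by the union. So $f(\CV_j\cap\CV_{j+1})\le f(\CV_j)$. We may thus replace $\CV_j$ by the intersection, and minimality forces $\CV_j\subset\CV_{j+1}$. Finally, delete repetitions.
\end{proof}

\section{Corollaries for eigenvalues and embedded balls}\label{sec:cor}

In the last two sections, bounded means bounded in terms of $k$. Recall that $h(M)$ is the infimum of $\area(\D U)/\vol(U)$ over domains $U$ with $\vol(U)\le\frac12\vol(M)$. Buser's inequality \cite{Buser} states that $\lambda_1(M)\le4h(M)+10h(M)^2$ for a closed hyperbolic 3-manifold.

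\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $M$ is orientable, and take the increasing sequence of Theorem \ref{thm:sweep}. Let $U_j$ be the cone on the union of the dual cells in $\Theta$ of the vertices in $\CV_j$. The cone on a curve in $\D\Theta$ has area at most the length of the curve. The cone on a subsurface of $\D\Theta$ has volume at most the area of the subsurface. So the areas of the $\D U_j$ are bounded, and $\vol(U_j)$ increases from $0$ to $\vol(M)$ in bounded steps. If $M$ is not orientable, we get sets with the same properties by projecting from the orientation cover, whose rank is at most $2k-1$.

If $\vol(M)$ is large, some $U_j$ has volume between $\frac14\vol(M)$ and $\frac12\vol(M)$, so $h(M)\vol(M)$ is bounded. The same is true if $\vol(M)$ is bounded, because $M$ contains an embedded ball of definite radius. That ball also gives a universal upper bound for $h(M)$, so Buser's inequality gives the bound on $\lambda_1(M)$.
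\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balls}]
Passing to the orientation cover, we may assume that $M$ is orientable. Suppose first that it is convex cocompact. Given an embedded ball of large radius $\rho$ in the convex core, let $B$ be the concentric ball of radius $\rho-w-2$. It lies in $\Theta$, and its vertices are $w$-central.

The frontier edges of each set $\CV_j$ in Theorem \ref{thm:sweep} are covered by boundedly many disjoint balls of bounded radius. The complement of these balls in $B$ is connected. So either $\CV_j$ or its complement contains only boundedly many vertices of $B$. But $|\CV_j\cap B|$ changes in unit steps from zero to within $w$ of the number of vertices of $B$. Hence that number is bounded, and so is $\rho$.

In general, a finitely generated torsion-free Kleinian group is a geometric limit of convex cocompact groups that are quotients of it. Indeed, it is a strong limit of geometrically finite groups by the Density Theorem \cite{NS,Ohshika}. The rank one cusps of those groups can be opened \cite{Ohshika2}, and their rank two cusps can be Dehn filled \cite{BO,Comar}, by arbitrarily small deformations. The approximating groups have rank at most $k$. Under geometric convergence, every limit point of the limit group is a limit of limit points of the approximating groups. So an embedded ball in the convex core of $M$ gives embedded balls of nearly the same radius in the approximating convex cores, and the theorem follows.
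\end{proof}

\section{Heegaard genus}\label{sec:genus}

Theorem \ref{thm:sweep} cuts $M$ into layers of bounded topology, but does not bound the number of layers. For that we use the following two results. An action on a tree is \emph{$K$-acylindrical} if no nontrivial element fixes a segment of length greater than $K$.

\begin{sat}[DeBlois \cite{DeBlois}]\label{thm:deblois}
Let $S$ be a connected two-sided incompressible surface of genus $g$ in a closed orientable hyperbolic 3-manifold $M$. If $S$ is not a fiber or a semi-fiber, then the action of $\pi_1M$ on the dual tree is $(14g-12)$-acylindrical.
\end{sat}

\begin{sat}[Weidmann \cite{Weidmann}]\label{thm:weidmann}
If a non-cyclic, freely indecomposable group of rank $k$ acts minimally and $K$-acylindrically on a tree, then the quotient graph has at most $1+2K(k-1)$ vertices.
\end{sat}

For a compact 3-manifold $B$, let $\eta(B)$ be the least number of handles in a handle decomposition. It bounds the Heegaard genus. Gluing along a compact surface increases $\eta$ by at most the number of handles in a decomposition of that surface.

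\begin{proof}[Proof of Theorem \ref{thm:genus}]
Take the increasing sequence of Theorem \ref{thm:sweep}. Let $Y_j$ be the union of the dual cells in $\Theta$ of the vertices in $\CV_j$, together with the tubes whose boundary vertices all lie in $\CV_j$. The surface $\D Y_j$ consists of boundedly many dual 2-cells and boundedly many proper subsurfaces of tori, with boundedly many boundary curves. So it has bounded total Betti number. Moreover $Y_{j+1}$ is obtained from $Y_j$ by adding a ball and possibly a solid torus, using boundedly many handles. Thus $M$ has a handle decomposition in which all intermediate surfaces have bounded topology.

A thin decomposition in the sense of Scharlemann and Thompson \cite{ST} minimizes, in particular, the largest complexity of these surfaces. Since $M$ is irreducible, its thin levels are incompressible and contain no spheres. They cut $M$ into linearly ordered, possibly disconnected \emph{layers}, each with a Heegaard surface of bounded topology. So the layers have bounded $\eta$ and the thin levels have bounded topology.

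A \emph{block} is a union $B$ of consecutive layers that does not include the last one. It is irreducible and atoroidal, with incompressible boundary of bounded topology. Its characteristic submanifold $J$ \cite{JS,Johannson} consists of $I$-bundles and solid tori. The frontier of $J$ consists of essential annuli, whose number is bounded in terms of $\chi(\D B)$. Hence $\eta(J)$ is bounded, as are the number and the Euler characteristics of the components of $\overline{B\setminus J}$.

Call $B$ \emph{simple} if all these components are handlebodies. In that case $\eta(B)$ is bounded. If $B$ is not simple, compress the boundary of a component that is not a handlebody, as far as possible within that component. The component is $\pi_1$-injective in $M$. So we obtain a closed connected two-sided surface of bounded genus in the interior of $B\setminus J$ that is incompressible in $M$.

Starting from the first layer, choose consecutive blocks $B_1,\dots,B_m$, each as short as possible subject to not being simple, for as long as we can. Each $B_a$ is the union of a simple block, possibly empty, and one layer. So is the remainder of $M$. Thus $\eta(M)$ is at most a bounded multiple of $m+1$, and it remains to bound $m$.

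Let $J_a$ be the characteristic submanifold of $B_a$, and let $S_a\subset B_a\setminus J_a$ be a surface as above. All the $S_a$ have genus at most a bounded number $g$. If one is a fiber or semi-fiber, then $\eta(M)$ is bounded and we are done. Otherwise consider the tree dual to $S_1\cup\dots\cup S_m$. The action of $\pi_1M$ on it is minimal, because no complementary component has its fundamental group carried by its only boundary surface. We claim that the action is $28g$-acylindrical.

Let $\gamma\ne1$ fix a segment, whose edges correspond to consecutive planes in $\BH^3$. Each plane lies in a component $\tilde B$ of the preimage of some $B_a$. Since $\tilde B$ is connected, the planes of the segment that lie in $\tilde B$ are consecutive. They are all lifts of $S_a$, so there are at most $14g-12$ of them by Theorem \ref{thm:deblois}.

Suppose that three different components occur. Then some plane $P\subset\tilde B$ separates two planes of the segment that lie outside $\tilde B$. These lie beyond boundary planes $P_1$ and $P_2$ of $\tilde B$, on opposite sides of $P$. The element $\gamma$ preserves $\tilde B$, $P_1$ and $P_2$, so it determines an essential singular annulus in $B_a$. By the enclosing property of the characteristic submanifold, this annulus is properly homotopic into $J_a$. Lifting, we get a path from $P_1$ to $P_2$ in the preimage of $J_a$. That path misses $P$, a contradiction. The claim follows.

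By Theorem \ref{thm:weidmann}, the quotient graph has at most $1+56g(k-1)$ vertices. Its first Betti number is at most $k$, and it has $m$ edges. So $m\le56g(k-1)+k$, which completes the proof.
\end{proof}

\end{document}
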